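\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\xc}{\mathrm{xc}}
\newcommand{\TSP}{\mathrm{TSP}}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ls}{\mathsf{L}}
\newcommand{\Js}{\mathsf{J}}

\begin{document}

\title{An Optimal Lower Bound on Linear Programs for TSP in Degree-$3$ Graphs
via Odd Cuts and Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Linear Programs for TSP in Degree-$3$ Graphs}
\institute{}
\maketitle

\begin{abstract}
We construct $n$-vertex cubic graphs for which every linear programming
formulation of the traveling salesman problem has $2^{\Omega(n)}$ inequalities,
however many auxiliary variables it uses. We prove the same for the perfect
matching problem. Both bounds are unconditional, and optimal up to the constant
in the exponent. The best previous bound for any explicit $0/1$-polytope of
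dimension $O(n)$ was $2^{\Omega(n/\log n)}$, by G\"o\"os, Jain and Watson. For
matchings in cubic graphs, the theorem of Rothvoss gives $2^{\Omega(\sqrt n)}$.
Our proof shows that a small formulation barely notices a change at two adjacent
vertices of an expander. A Fourier argument extends this to two distant
vertices, without paying for the length of a path between them.

\vspace{5mm}\noindent{\bf Key words.} Traveling Salesman Problem, Cubic Graph,
Perfect Matching, Extension Complexity, Expander
\end{abstract}

\section{Introduction}

Graphs of maximum degree 3 are the sparsest graphs on which the traveling
salesman problem (TSP) is hard, and they are a standard test for exact
algorithms. Eppstein~\cite{Epp} solved this case in $O^*(1.260^n)$ time and
polynomial space, and Xiao and Nagamochi~\cite{XN} reached $O^*(1.2312^n)$.
Bodlaender \emph{et al.}~\cite{BCKN} obtained a smaller base with exponential
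space, and Gaspers~\cite{Gas} improved the path decompositions on which that
approach relies. This line of work raises the question whether the base can
approach 1. The usual reason for answering no was the Exponential Time
Hypothesis. Recent manuscripts claim to refute that hypothesis, and they would
put Hamiltonicity in subexponential time~\cite{ALSX}. It is therefore natural to
ask for which methods an exponent linear in $n$ is provably necessary.

We answer this question for linear programming, the main tool for solving TSP
exactly in practice. Yannakakis~\cite{Yan} asked how many inequalities are
needed to describe the tours of a graph when auxiliary variables are allowed.
Fiorini \emph{et al.}~\cite{FMPTW} gave the first superpolynomial bound.
Rothvoss~\cite{Rot17} proved the bound $2^{\Omega(n)}$ for tours and for perfect
matchings of the complete graph $K_n$. These polytopes have dimension
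$\Theta(n^2)$, so for $n$-vertex cubic graphs his theorem yields only
$2^{\Omega(\sqrt n)}$. A counting argument shows that some $0/1$-polytopes in
$\mathbb{R}^n$ need $2^{\Omega(n)}$ inequalities~\cite{Rot13}, but it gives no
example. To our knowledge, the best bound for an explicit polytope in
$\mathbb{R}^n$ has been $2^{\Omega(n/\log n)}$, proved by G\"o\"os, Jain and
Watson~\cite{GJW} for independent sets.

In this paper we prove the bound $2^{\Omega(n)}$ for both the tours and the
perfect matchings of explicit $n$-vertex cubic graphs (Theorem~\ref{thm:main}).
Every $0/1$-polytope in $\mathbb{R}^m$ has a formulation with at most $2^m$
inequalities, so the worst case for both problems is $2^{\Theta(n)}$. The result
extends Rothvoss's theorem from complete graphs to cubic graphs. It also removes
the logarithm from the bound of~\cite{GJW}, and so gives explicit polytopes whose
complexity is exponential in their dimension.

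Several ingredients come from earlier work. From Rothvoss~\cite{Rot17} we take
the comparison of matchings that cross an odd cut in one, three and more edges,
together with the use of an intersecting family. The conditioning on a random
product structure goes back to Razborov~\cite{Raz}. Its treatment by mutual
information and Hellinger distance follows Bar-Yossef \emph{et al.}~\cite{BJKS}
and, for matchings, Braun and Pokutta~\cite{BP}. The use of an expander
follows~\cite{GJW}, where distant vertices are joined by paths of length
$\Theta(\log n)$; this is the source of the logarithm there. Our new step is to
arrange the graph so that the changes we study form a group of translations.
Their effect is then described by a probability distribution on cuts, and
expansion can be applied to each cut separately, as in lower bounds for
$\ell_1$-embeddings~\cite{LLR}. No paths are needed.

\section{Preliminaries}

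All graphs are simple and undirected. A graph is \emph{cubic} if all its degrees
are 3. For a vertex set $U$, let $\cut(U)$ be the set of edges with exactly one
end in $U$. We identify a set with its indicator vector over $\mathbb{F}_2$, so
$+$ is symmetric difference and $|t|$ is the number of ones in $t$. We call $t$
\emph{odd} or \emph{even} according to $|t|$. For a nonnegative vector $q$, the
vector $\sqrt q$ is taken coordinatewise. Norms are Euclidean.

\subsection{Forced TSP and extended formulations}

A \emph{tour} is a Hamiltonian cycle. Let $\TSP(G)$ and $\PM(G)$ be the convex
hulls in $\mathbb{R}^{E(G)}$ of the tours and of the perfect matchings of $G$.
As in~\cite{Epp,XN}, we may declare a set $F$ of edges \emph{forced}. The tours
that contain $F$ span a face of $\TSP(G)$.

An \emph{extended formulation} of a polytope $P$ is a system of linear equations
and inequalities whose solution set is mapped onto $P$ by an affine map. The
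\emph{extension complexity} $\xc(P)$ is the least number of inequalities in such
a system. We write $Q\preceq P$ if $Q$ is an affine image of a face of $P$. This
relation is transitive, and $Q\preceq P$ implies $\xc(Q)\le\xc(P)$.

\begin{lemma}[Yannakakis~\cite{Yan}]\label{lem:factor}
Let $P$ be a nonempty polytope and $r=\xc(P)+1$. There are nonnegative functions
$f_1,\dots,f_r$ and $g_1,\dots,g_r$ such that
$\varphi(x)=\sum_{i=1}^r f_i(\varphi)g_i(x)$ for every $x\in P$ and every affine
function $\varphi$ that is nonnegative on $P$.
\end{lemma}

\begin{proof}
Take a smallest formulation and fix a preimage of each $x\in P$. Let
$g_1(x),\dots,g_{r-1}(x)$ be the slacks of the inequalities at this preimage, and
let $g_r=1$. By Farkas' lemma, $\varphi$ is a nonnegative combination of these
functions. \qed
\end{proof}

\subsection{Expanders}

An \emph{$(N,d,\lambda)$-graph} is a $d$-regular graph on $N$ vertices whose
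adjacency eigenvalues, apart from the largest, have absolute value at most
$\lambda$. Let $e(X,Y)$ be the number of edges between disjoint vertex sets $X$
and $Y$. The expander mixing lemma (see~\cite{HLW}) gives
\begin{equation}\label{eq:mix}
 e(X,Y)\ \ge\ \frac dN\,|X||Y|-\lambda\sqrt{|X||Y|}.
\end{equation}
For fixed $d\ge3$ and $\varepsilon>0$ and all sufficiently large $N$ with $Nd$
even, an $(N,d,2\sqrt{d-1}+\varepsilon)$-graph can be constructed
deterministically in polynomial time~\cite{Alon}.

\subsection{An information inequality}

The following standard fact is the only place where the size of a formulation
enters the proof.

\begin{lemma}\label{lem:cube}
For each $z\in\{0,1\}^m$ let $q_z\in\mathbb{R}^r$ be a nonnegative vector with
coordinate sum $2$. Let $q^{j,c}$ be the average of $q_z$ over all $z$ with
$z_j=c$. Then
\[
 \sum_{j=1}^m\bigl\|\sqrt{q^{j,0}}-\sqrt{q^{j,1}}\bigr\|^2\ \le\ 8\ln r .
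\]
\end{lemma}

\begin{proof}
Choose $Z\in\{0,1\}^m$ uniformly, and then $Y\in\{1,\dots,r\}$ with
$\Pr[Y=i\mid Z=z]=q_z(i)/2$. The bits of $Z$ are independent, so the mutual
informations satisfy $\sum_j I(Y;Z_j)\le I(Y;Z)\le\ln r$.

Fix $j$, and put $u_i=q^{j,0}(i)/2$ and $v_i=q^{j,1}(i)/2$. The event $Y=i$ has
probability $(u_i+v_i)/2$. Given this event, $Z_j=0$ with probability
$u_i/(u_i+v_i)$. Summing over the events of positive probability, Pinsker's
inequality gives
\[
 I(Y;Z_j)\ \ge\ \sum_i\frac{(u_i-v_i)^2}{4(u_i+v_i)}
 \ \ge\ \frac14\sum_i(\sqrt{u_i}-\sqrt{v_i})^2
 \ =\ \frac18\bigl\|\sqrt{q^{j,0}}-\sqrt{q^{j,1}}\bigr\|^2 .
\]
Summing over $j$ proves the lemma. \qed
\end{proof}

\section{Reductions to cubic graphs}

We first show that it suffices to treat perfect matchings in a sparse graph. The
passage from matchings to tours is a sparse version of a reduction of
Yannakakis~\cite{Yan}. It joins the cycles of a 2-factor by switching on
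4-cycles, as in Eppstein's polynomially solvable case of forced TSP~\cite{Epp}.

\subsection{Splitting vertices}

Let $G$ be a graph with $m$ edges and minimum degree at least 2 that has a
perfect matching. Replace each vertex $v$, of degree $g$ say, by a path
$v_1w_1v_2\cdots w_{g-1}v_g$. Attach the $g$ old edges at $v$ to
$v_1,\dots,v_g$, one to each. Call the result $G_1$.

\begin{lemma}\label{lem:split}
The graph $G_1$ has at most $4m$ vertices, each of degree $2$ or $3$. Every cycle
of $G_1$ contains a vertex of degree $2$, and $\PM(G)\preceq\PM(G_1)$.
\end{lemma}

\begin{proof}
The size and the degrees are immediate. The old edges form a matching in $G_1$.
So every cycle uses a new edge, and hence contains some $w_i$.

In a perfect matching of $G_1$, the vertices $w_1,\dots,w_{g-1}$ are matched to
all but one of $v_1,\dots,v_g$. Thus exactly one old edge at $v$ is used.
Conversely, the path has a perfect matching after the removal of any one $v_i$.
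Hence projection onto the old edges maps $\PM(G_1)$ onto $\PM(G)$. \qed
\end{proof}

\subsection{From matchings to tours}

\begin{lemma}\label{lem:cubic}
For every even $n\ge24m$ one can construct, in time polynomial in $n$, cubic
graphs $G'$ and $G''$ on $n$ vertices with $\PM(G)\preceq\PM(G')$ and
$\PM(G)\preceq\TSP(G'')$.
\end{lemma}

\begin{proof}
Take two copies of $G_1$ and join the two copies of each vertex of degree 2 by an
edge, called a \emph{rung}. The resulting graph $G_2$ is cubic and has at most
$8m$ vertices. The face of $\PM(G_2)$ on which all rungs have value 0 projects
onto $\PM(G_1)$.

Let the rungs be $u_j\bar u_j$ for $1\le j\le\kappa$, where $2\le\kappa\le4m$.
Replace the $j$th rung by a path $u_js_jt_j\bar u_j$. Add a new cycle
$s'_1t'_1s'_2t'_2\cdots s'_\kappa t'_\kappa$, called the \emph{ring}, and add the
edges $s_js'_j$ and $t_jt'_j$. The resulting graph $G_3$ is cubic and has at most
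$24m$ vertices. Force the edges $u_js_j$, $t_j\bar u_j$ and $t'_js'_{j+1}$ for
all $j$, with indices modulo $\kappa$. We claim that the sets of edges of the
first copy of $G_1$ that are left unused by tours through the forced edges are
exactly the perfect matchings of $G_1$.

A tour omits one edge at each vertex, and it omits no forced edge. So at each
vertex of the first copy it omits exactly one edge of that copy, and these edges
form a perfect matching.

Conversely, let $M$ be a perfect matching of $G_1$. Delete from $G_3$ both copies
of $M$ and all edges $s_js'_j$ and $t_jt'_j$. What remains is a 2-factor that
contains the ring and all forced edges. By Lemma~\ref{lem:split}, each of its
cycles other than the ring contains some edge $s_jt_j$. For each such cycle in
turn, choose one such $j$ and replace $s_jt_j$ and $s'_jt'_j$ by $s_js'_j$ and
$t_jt'_j$. This merges the cycle into the cycle grown from the ring. We end with
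a tour that contains the forced edges and omits exactly $M$ in the first copy.

The claim shows that $x\mapsto(1-x_e)_{e\in E(G_1)}$ maps a face of $\TSP(G_3)$
onto $\PM(G_1)$.

Finally, we pad $G_2$ and $G_3$ to $n$ vertices by repeatedly replacing a vertex
with a triangle. Tours before and after a replacement correspond bijectively. So
do the old perfect matchings and the new ones that use exactly one edge leaving
the triangle, and the latter span a face. Thus each old polytope is $\preceq$ the
new one. \qed
\end{proof}

\section{The graph and its frames}\label{sec:graph}

Fix an $(N,d,\lambda)$-graph $H$ with vertex set $W$, where $d\ge1$ and
$\lambda\le d/100$. A graph with an edge has an eigenvalue at most $-1$, so
$N>d\ge100$.

\subsection{The graph}

For each edge $e=uv$ of $H$, add a new vertex $h_e$ adjacent to $u$ and $v$. Let
$V$ consist of $W$ and the vertices $h_e$, and put $\ell=|V|=N+dN/2$. We call the
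$3dN/2$ edges $uv$, $uh_e$ and $vh_e$ \emph{links}. They are partitioned into
triangles, one for each edge of $H$.

Next add two \emph{reservoirs} $R_0$ and $R_1$. They are sequences of $3\ell$ and
$2\ell$ new vertices, respectively. Two vertices of the same reservoir are
adjacent if their positions differ by 1 or 2. Number the vertices of $V$, and
join the $j$th one to the vertex in position $2j$ of each reservoir. Call the
resulting graph $G_H$. It has minimum degree at least 2 and at most
$15\ell\le15dN$ edges.

\subsection{Labelings and plans}

A \emph{labeling} is an odd vector $a\in\mathbb{F}_2^V$. It defines the set
$U_a=R_1\cup\{v\in V: a_v=1\}$, which has odd size. Every perfect matching meets
$\cut(U_a)$. Hence the affine function
\[
 \varphi_a(x)=\sum_{e\in\cut(U_a)}x_e-1
\]
is nonnegative on $\PM(G_H)$.

A \emph{plan} is a pair $(\mu,b)$, where $\mu$ is a matching of links and $b$ is
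an even vector on the vertices of $V$ not covered by $\mu$.

\begin{lemma}\label{lem:plan}
For each plan $(\mu,b)$ there is a perfect matching $M$ of $G_H$ such that, for
every labeling $a$,
\begin{equation}\label{eq:slack}
 \varphi_a(M)=|\{uv\in\mu: a_u\ne a_v\}|
 +|\{v\text{ not covered by }\mu: a_v\ne b_v\}|-1 .
\end{equation}
\end{lemma}

\begin{proof}
Start with $\mu$, and match each uncovered $v\in V$ to its neighbor in $R_{b_v}$.
This leaves $2\ell-|b|$ vertices in $R_1$ and $3\ell-(\ell-2|\mu|-|b|)$ vertices
in $R_0$. Both numbers are even. Only even positions have been used, so
consecutive remaining vertices of a reservoir are adjacent, and we pair them in
order. No edge inside a reservoir lies in $\cut(U_a)$, and (\ref{eq:slack})
follows. \qed
\end{proof}

Put $r=\xc(\PM(G_H))+1$. By Lemma~\ref{lem:factor}, there are nonnegative
functions $f_i$ on labelings and $g_i$ on plans such that the right-hand side of
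(\ref{eq:slack}) equals $\sum_{i=1}^r f_i(a)g_i(\mu,b)$. We fix these functions
from now on. Our goal is to prove $\ln r=\Omega(N)$.

\subsection{Cells and frames}

Given a labeling and a plan, we say that a link $p$ is in one of the following
states, where $c\in\{0,1\}$:
\begin{itemize}
\item $\Js_c$ (joined) if both ends of $p$ have label $c$ and $p\in\mu$;
\item $\Ls_c$ (loose) if both ends of $p$ have label $c$, are not covered by
$\mu$, and have $b$-value $c$.
\end{itemize}
In none of these four states do the ends of $p$ contribute to (\ref{eq:slack}).
The states form a chain $\Ls_0,\Js_0,\Js_1,\Ls_1$. The first and third steps of
the chain change only the plan, and the second changes only the labeling.

A \emph{cell} is a link together with one of three \emph{types}. Each type allows
two consecutive states:
\[
 \text{type }0:\ \{\Ls_0,\Js_0\},\qquad
 \text{type }{*}:\ \{\Js_0,\Js_1\},\qquad
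 \text{type }1:\ \{\Js_1,\Ls_1\}.
\]
A \emph{frame} $\omega$ is a set of cells whose links are pairwise
vertex-disjoint. Let $V_\omega$ be the set of vertices of $V$ that lie in no
cell, and put $W_\omega=W\cap V_\omega$.

For an odd vector $t$ and an even vector $s$ on $V_\omega$, define two sets.
\begin{itemize}
\item $A_\omega(t)$ consists of the labelings that equal $t$ on $V_\omega$, equal
$c$ on each cell of type $c\in\{0,1\}$, and are constant on each cell of type $*$.
\item $B_\omega(s)$ consists of the plans in which $V_\omega$ is uncovered and has
$b$-values $s$, each cell of type $*$ is in $\mu$, and each cell of type
$c\in\{0,1\}$ either is in $\mu$ or has both ends uncovered with $b$-value $c$.
\end{itemize}
A cell contributes an even number of ones to $a$ and to $b$, so all these choices
give valid labelings and plans. The product $A_\omega(t)\times B_\omega(s)$ is
therefore a \emph{cube}: its elements are obtained by choosing one of the two
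allowed states independently in each cell. On this cube, (\ref{eq:slack}) has the
constant value $|t+s|-1$.

Let $\alpha_i(t)$ be the average of $f_i$ over $A_\omega(t)$, and let $\beta_i(s)$
be the average of $g_i$ over $B_\omega(s)$. Both depend on $\omega$. The average
of $f_ig_i$ over the cube is $\alpha_i(t)\beta_i(s)$, so
\begin{equation}\label{eq:frame}
 \sum_{i=1}^r\alpha_i(t)\beta_i(s)=|t+s|-1 .
\end{equation}

\section{The analysis}

For a frame $\omega$, a 3-element set $T\subseteq W_\omega$ and an odd vector $t$
on $V_\omega$, put
\[
 \psi_t=\Bigl(\sqrt{\alpha_i(t)\,\beta_i(t+T)}\Bigr)_{i=1}^r .
\]
By (\ref{eq:frame}), $\|\psi_t\|^2=2$. For an even set $P\subseteq V_\omega$, put
\[
 D_{\omega,T}(P)=\Ex_t\,\|\psi_t-\psi_{t+P}\|^2 .
\]
Here and below, $\Ex_t$ is the average over all odd vectors on $V_\omega$. We
suppress the dependence of $\psi$ on $\omega$ and $T$.

We first show that $D_{\omega,T}(P)$ is large on average over arbitrary pairs $P$.
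We then pass from arbitrary pairs to the edges of $H$, and from these to single
links. Finally, we bound the total effect of single links in terms of $\ln r$.

\subsection{Arbitrary pairs}

\begin{lemma}\label{lem:far}
Let $\omega$ be a frame with $|W_\omega|\ge5$. Choose a $3$-set
$T\subseteq W_\omega$ uniformly, and then a $2$-set $P\subseteq W_\omega\setminus T$
uniformly. Then $\Ex\,D_{\omega,T}(P)\ge4/5$.
\end{lemma}

\begin{proof}
Condition on the 5-set $K=T\cup P$. Then $P$ is uniform among the ten pairs in
$K$, and $T=K+P$. Put $\rho_i(t)=\alpha_i(t)\beta_i(t+K)$. By (\ref{eq:frame}),
$\sum_i\rho_i(t)=4$ for every odd $t$.

Fix $i$ and $t$. Suppose that $P$ and $Q$ are disjoint pairs in $K$ with
$\rho_i(t+P)>0$ and $\rho_i(t+Q)>0$. Then $\alpha_i(t+P)\,\beta_i(t+Q+K)>0$. But
$|P+Q+K|=1$, so (\ref{eq:frame}) says that this product is 0. Hence the pairs
$P\subseteq K$ with $\rho_i(t+P)>0$ intersect one another. They form a star or a
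triangle on $K$, so there are at most four of them.

For $T=K+P$, regrouping the four factors under the square root gives
\begin{align*}
 \langle\psi_t,\psi_{t+P}\rangle
 &=\sum_i\sqrt{\alpha_i(t)\,\beta_i(t+K+P)\,\alpha_i(t+P)\,\beta_i(t+K)}\\
 &=\sum_i\sqrt{\rho_i(t)\,\rho_i(t+P)} .
\end{align*}
For $y,z\ge0$ we have
$\sqrt{yz}\le\frac12y\,\mathbf{1}[z>0]+\frac12z\,\mathbf{1}[y>0]$. The map
$t\mapsto t+P$ is an involution on the odd vectors, so
\[
 \Ex_t\langle\psi_t,\psi_{t+P}\rangle
 \ \le\ \Ex_t\sum_i\rho_i(t)\,\mathbf{1}[\rho_i(t+P)>0].
\]
Summed over the ten pairs $P$, the right-hand side is at most $4\cdot4=16$. Since
$D_{\omega,T}(P)=4-2\,\Ex_t\langle\psi_t,\psi_{t+P}\rangle$, the average of
$D_{\omega,T}(P)$ over the ten pairs is at least $4-32/10=4/5$. \qed
\end{proof}

\subsection{From arbitrary pairs to edges}

The next lemma replaces the routing of pairs along paths.

\begin{lemma}\label{lem:expand}
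Let $\omega$ have at most $N/8$ cells. Let $T\subseteq W_\omega$ be a $3$-set, put
$W'=W_\omega\setminus T$, and let $P$ be a uniform $2$-subset of $W'$. Then
\[
 \Ex_P\,D_{\omega,T}(P)\ \le\
 \frac{10}{dN}\sum_{e\in E(H[W'])}D_{\omega,T}(e)+\frac25 .
\]
\end{lemma}

\begin{proof}
Put $\psi_t=0$ for even $t$. For $S\subseteq V_\omega$, let
\[
 \widehat\psi(S)=2^{-|V_\omega|}\sum_{t\subseteq V_\omega}(-1)^{|S\cap t|}\,\psi_t
 \ \in\ \mathbb{R}^r .
\]
Half of all vectors $t$ are odd, and $\|\psi_t\|^2=2$ for those. By Parseval's
identity, $\nu(S)=\|\widehat\psi(S)\|^2$ is therefore a probability distribution
on the subsets of $V_\omega$.

Let $Q\subseteq V_\omega$ be even. The function $t\mapsto\psi_t-\psi_{t+Q}$
vanishes on even $t$. Its Fourier coefficient at $S$ is $2\widehat\psi(S)$ if
$|S\cap Q|$ is odd, and 0 otherwise. A second use of Parseval's identity gives
\begin{equation}\label{eq:cuts}
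 D_{\omega,T}(Q)=8\Pr_{S\sim\nu}\bigl[\,|S\cap Q|\text{ is odd}\,\bigr].
\end{equation}

Now fix $S$, and put $X=W'\cap S$ and $Y=W'\setminus S$. By (\ref{eq:mix}) and
$\sqrt{|X||Y|}\le N/2$,
\[
 |X||Y|\ \le\ \frac Nd\,e(X,Y)+\frac{\lambda N^2}{2d}.
\]
We have $|W'|\ge N-N/4-3\ge N/2$, and hence $\binom{|W'|}{2}\ge N^2/10$. Using
$\lambda\le d/100$, we obtain
\[
 \Pr_P\bigl[\,|S\cap P|\text{ is odd}\,\bigr]
 =\frac{|X||Y|}{\binom{|W'|}{2}}
 \ \le\ \frac{10}{dN}\,e(X,Y)+\frac1{20}.
\]
Here $e(X,Y)$ is the number of edges $e$ of $H[W']$ with $|S\cap e|$ odd. Average
over $S\sim\nu$, multiply by 8, and apply (\ref{eq:cuts}) on both sides. \qed
\end{proof}

\subsection{From edges to links}

The chain of states in Section~\ref{sec:graph} flips the two ends of a link only
when they have equal labels. The triangles were added to overcome this
restriction.

Call a link \emph{open} for $(\omega,T)$ if both its ends lie in
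$V_\omega\setminus T$. For an open link $p$, put
\[
 \delta_t(p)=\begin{cases}
 \|\psi_t-\psi_{t+p}\|^2&\text{if $t$ is constant on $p$,}\\
 0&\text{otherwise.}\end{cases}
\]
Let $\Delta(\omega,T,t)$ be the sum of $\delta_t(p)$ over all open links $p$.

\begin{lemma}\label{lem:triangle}
With $W'=W_\omega\setminus T$, we have
\[
 \sum_{e\in E(H[W'])}D_{\omega,T}(e)\ \le\ 4\,\Ex_t\,\Delta(\omega,T,t).
\]
\end{lemma}

\begin{proof}
Let $e=uv$ be an edge of $H[W']$, and put $h=h_e$, $p=uh$ and $p'=vh$. Every link
at $h$ contains $u$ or $v$, so $h$ lies in no cell. Thus $e$, $p$ and $p'$ are all
open. Note that $p+p'=e$.

If $t_u=t_v$, then $\|\psi_t-\psi_{t+e}\|^2=\delta_t(e)$. Otherwise $t_h$ equals
$t_u$ or $t_v$. If $t_h=t_u$, then $t$ is constant on $p$, and $t+p$ is constant
on $p'$. The case $t_h=t_v$ is symmetric. By the triangle inequality, in all cases
\[
 \|\psi_t-\psi_{t+e}\|^2\ \le\ \delta_t(e)
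 +2\delta_t(p)+2\delta_{t+p}(p')+2\delta_t(p')+2\delta_{t+p'}(p).
\]
Averaging over $t$ gives
$D_{\omega,T}(e)\le\Ex_t[\delta_t(e)+4\delta_t(p)+4\delta_t(p')]$. Different edges
of $H$ have edge-disjoint triangles, so the lemma follows by summing over $e$. \qed
\end{proof}

\subsection{The total effect of links}

Let $\mathcal{X}_j$ be the set of triples $\xi=(\omega,T,t)$ in which $\omega$ is
a frame with exactly $j$ cells, $T$ is a 3-subset of $W_\omega$, and $t$ is an odd
vector on $V_\omega$. Put $k=\lfloor N/8\rfloor$. A maximal matching of $H$ has
more than $N/4$ edges, so $\mathcal{X}_k$ is not empty.

\begin{lemma}\label{lem:local}
The average of $\Delta(\xi)$ over $\xi\in\mathcal{X}_k$ is at most $1728\,d\ln r$.
\end{lemma}

\begin{proof}
The \emph{cube of} $\xi=(\omega,T,t)$ is $A_\omega(t)\times B_\omega(t+T)$. At
each of its elements, the vector $(f_ig_i)_{i=1}^r$ has coordinate sum 2. The
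average of this vector over the cube has square root $\psi_t$.

Let $\xi'\in\mathcal{X}_{k+1}$, and let $p$ be the link of one of its cells. The
state of $p$ divides the cube of $\xi'$ into two halves. Average $(f_ig_i)_i$ over
each half, and let $\varepsilon(\xi',p)$ be the squared distance between the
square roots of the two averages. By Lemma~\ref{lem:cube},
\begin{equation}\label{eq:eps}
 \sum_p\varepsilon(\xi',p)\ \le\ 8\ln r
 \qquad\text{for every }\xi'\in\mathcal{X}_{k+1}.
\end{equation}

Let $\mathcal{Y}$ be the set of pairs $(\xi,p)$ such that
$\xi=(\omega,T,t)\in\mathcal{X}_k$, the link $p$ is open for $(\omega,T)$, and $t$
is 0 at both ends of $p$. For a type $\tau\in\{0,*,1\}$, define
$\xi^\tau\in\mathcal{X}_{k+1}$ by adding $p$ to $\omega$ as a cell of type $\tau$
and deleting the two coordinates of $p$ from $t$. The map
$(\xi,p,\tau)\mapsto(\xi^\tau,p)$ is a bijection from $\mathcal{Y}\times\{0,*,1\}$
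onto the elements of $\mathcal{X}_{k+1}$ with one marked cell. There are $3dN/2$
links, so
\[
 (k+1)\,|\mathcal{X}_{k+1}|=3|\mathcal{Y}|\ \le\ \tfrac92\,dN\,|\mathcal{X}_k| .
\]
As $k+1>N/8$, this gives
\begin{equation}\label{eq:count}
 |\mathcal{X}_{k+1}|\ \le\ 36\,d\,|\mathcal{X}_k| .
\end{equation}

Fix $(\xi,p)\in\mathcal{Y}$. Since $p$ avoids $T$, it is in state $\Ls_0$
throughout the cube of $\xi$. For each of the four states $\sigma$, let
$C_\sigma$ be the set obtained from this cube by putting $p$ into state $\sigma$
and changing nothing else. Then $C_{\Ls_0}$ is the cube of $\xi$, and $C_{\Ls_1}$
is the cube of $(\omega,T,t+p)$. The cubes of $\xi^0$, $\xi^*$ and $\xi^1$, divided
according to the state of $p$, are
\[
 C_{\Ls_0}\cup C_{\Js_0},\qquad C_{\Js_0}\cup C_{\Js_1},\qquad
 C_{\Js_1}\cup C_{\Ls_1}.
\]
The triangle inequality along this chain of three steps yields
\[
 \delta_t(p)=\delta_{t+p}(p)\ \le\ 3\sum_{\tau}\varepsilon(\xi^\tau,p).
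\]

Each nonzero term in $\sum_{\xi\in\mathcal{X}_k}\Delta(\xi)$ is $\delta_t(p)$ or
$\delta_{t+p}(p)$ for exactly one element of $\mathcal{Y}$. By the bijection above,
(\ref{eq:eps}) and (\ref{eq:count}),
\[
 \sum_{\xi\in\mathcal{X}_k}\Delta(\xi)
 \ \le\ 6\sum_{\xi'\in\mathcal{X}_{k+1}}\sum_p\varepsilon(\xi',p)
 \ \le\ 48\,|\mathcal{X}_{k+1}|\ln r
 \ \le\ 1728\,d\,|\mathcal{X}_k|\ln r .
\]
This proves the lemma. \qed
\end{proof}

\subsection{Overall analysis}

\begin{theorem}\label{thm:expander}
Let $H$ be an $(N,d,\lambda)$-graph with $d\ge1$ and $\lambda\le d/100$. Then
\[
 \xc(\PM(G_H))\ \ge\ e^{N/172800}-1 .
\]
\end{theorem}

\begin{proof}
Let $\omega$ be any frame with $k$ cells, and choose $T$ and $t$ uniformly and
independently. Lemmas~\ref{lem:far}, \ref{lem:expand} and~\ref{lem:triangle} give
\[
 \frac45\ \le\ \frac{40}{dN}\,\Ex_{T,t}\,\Delta(\omega,T,t)+\frac25 ,
\]
that is, $\Ex_{T,t}\,\Delta(\omega,T,t)\ge dN/100$. This holds for every such
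$\omega$, so the average of $\Delta$ over $\mathcal{X}_k$ is at least $dN/100$.
By Lemma~\ref{lem:local}, $\ln r\ge N/172800$. \qed
\end{proof}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. For every sufficiently
large even $n$, one can construct in polynomial time $n$-vertex cubic graphs $G'$
and $G''$ such that
\[
 \xc(\PM(G'))\ \ge\ 2^{cn}\qquad\text{and}\qquad\xc(\TSP(G''))\ \ge\ 2^{cn}.
\]
Hence the largest extension complexity of the traveling salesman polytope of an
$n$-vertex cubic graph is $2^{\Theta(n)}$, and the same holds for the perfect
matching polytope.
\end{theorem}

\begin{proof}
Put $d=50000$, so that $2\sqrt{d-1}+1\le d/100$, and put
$N=\lfloor n/(360d)\rfloor$. Construct an $(N,d,d/100)$-graph $H$ by~\cite{Alon}.
The graph $G_H$ has $m\le15dN$ edges, so $n\ge24m$. It has a perfect matching by
Lemma~\ref{lem:plan}, applied with $\mu=\emptyset$ and $b=0$. The lower bounds now
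follow from Lemma~\ref{lem:cubic} and Theorem~\ref{thm:expander}.

For the upper bounds, each polytope has at most $2^{3n/2}$ vertices. It is
therefore an affine image of a simplex with at most that many facets. \qed
\end{proof}

\begin{corollary}
There are explicit $4$-regular graphs on $n$ vertices whose independent set
polytopes have extension complexity $2^{\Omega(n)}$.
\end{corollary}

\begin{proof}
The independent sets of the line graph of $G'$ are the matchings of $G'$, and the
perfect matchings span a face of their convex hull. \qed
\end{proof}

The last consequence applies to any branch-and-search scheme whose search tree
does not depend on the edge costs and whose leaves are described by linear
programs.

\begin{corollary}
Suppose that the set of tours of $G''$ is the union of $s$ sets, and that the
convex hull of each set has extension complexity at most $\sigma$. Then
$s(\sigma+1)\ge2^{cn}$.
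\end{corollary}

\begin{proof}
By Balas's theorem~\cite{Bal}, the convex hull of a union of polytopes
$P_1,\dots,P_s$ has extension complexity at most $\sum_j(\xc(P_j)+1)$. \qed
\end{proof}

\section{Concluding Remarks}

We have shown that an exponent linear in $n$ is unavoidable for linear
programming formulations of TSP in degree-3 graphs. The obstacle is already the
parity of cuts, since the proof uses only the inequalities saying that a perfect
matching must leave every odd set. The main step is identity (\ref{eq:cuts}),
which represents the effect of all translations at once by a single distribution
on cuts. The same step may help with other lower bounds that lose a logarithm by
routing in an expander.

The theorem concerns linear programs. It does not bound the running time of
arbitrary algorithms, and our proof does not extend to semidefinite programs. The
constant is also very small: the proof gives $c=10^{-13}$, which we have not tried
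to optimize. The best base of the exponent remains open, as does the question
whether the bound $2^{\Omega(n)}$ holds for almost all cubic graphs.

\end{document}
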